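\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\overline{\mathcal M}}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sq}{\sqrt{-1}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Exp}{Exp}
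\DeclareMathOperator{\rk}{rk}

\title[Partially positive symmetrized curvature operators]{Compact K\"ahler manifolds with $\frac n2$-positive symmetrized curvature operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove that a compact K\"ahler manifold of dimension $n\ge2$ with $\frac n2$-positive symmetrized (Calabi) curvature operator is biholomorphic to $\CP^n$. This confirms a conjecture of Wang and Yang and answers a question of Broder, Nienhaus, Petersen, Stanfield and Wink. The constant $\frac n2$ is optimal in every dimension, and we also classify the $\frac n2$-semipositive case. The proof combines a Bochner-Kodaira identity which yields Bott vanishing, a lower bound for the Fano index, and the Riemann-Roch theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge 2$, with holomorphic tangent bundle $T$. The \emph{symmetrized curvature operator}, or Calabi curvature operator \cite{CV60}, is the Hermitian endomorphism $\cR$ of $\Sym^2T$ given by
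\begin{equation}
\la\cR a,b\ra=\sum R_{i\bar jk\bar\ell}\,a^{ik}\,\overline{b^{j\ell}}.
\end{equation}
Let $\lambda_1\le\dots\le\lambda_N$ be its eigenvalues, where $N=n(n+1)/2$. For a real number $m\in[1,N]$, we say that $\cR$ is \emph{$m$-positive} (resp.\ \emph{$m$-semipositive}) if
\begin{equation}
\sigma_m:=\lambda_1+\dots+\lambda_{\lfloor m\rfloor}+(m-\lfloor m\rfloor)\lambda_{\lceil m\rceil}
\end{equation}
is positive (resp.\ nonnegative) at every point.

If $\cR$ is positive, so is the holomorphic bisectional curvature, and $M\cong\CP^n$ by Mori \cite{Mor79} and Siu-Yau \cite{SY80}. Under partial positivity the Bochner technique still determines the rational cohomology. Extending \cite{OT80}, Broder, Nienhaus, Petersen, Stanfield and Wink \cite{BNPSW25} showed that $M$ has the rational cohomology of $\CP^n$ when $\cR$ is $\frac n2$-positive. Wang and Yang \cite[Theorem~1.5 and Corollary~1.6]{WY25} derived this for $\lfloor\frac n2\rfloor$-positive $\cR$ from their Bochner-Kodaira formula with quadratic curvature term.

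In \cite[Conjecture~2.4]{WY25} it is conjectured that $\lfloor\frac n2\rfloor$-positivity forces $M$ to be biholomorphic to $\CP^n$, and \cite{BNPSW25} asks the same question for $\frac n2$-positivity. For K\"ahler-Einstein metrics, characterizations of $\CP^n$ by the spectrum of $\cR$ were recently given in \cite{ELNPSW26,DFL26}. To our knowledge, for general K\"ahler metrics the conjecture was known only for $1$-positive $\cR$. In this paper we prove it in the stronger of the two forms.

\subsection{Characterizations of the projective space and the hyperquadric}
The main result is the following.

\begin{thm}\label{main}
Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n\ge2$. If $\cR$ is $\frac n2$-positive, then $M$ is biholomorphic to $\CP^n$.
\end{thm}

For the standard metric on the hyperquadric $Q_n$, the eigenvalues of $\cR$ are $2-n,2,\dots,2$, and so $\sigma_m=2m-n$. Hence, in every dimension, Theorem~\ref{main} fails if $\frac n2$ is replaced by a larger number. The next result describes the borderline case.

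\begin{thm}\label{rigid}
Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n\ge2$. If $\cR$ is $\frac n2$-semipositive, then one of the following holds:
\begin{enumerate}
\item $M$ is biholomorphic to $\CP^n$;
\item $n\ge3$ and $(M,\omega)$ is holomorphically isometric, up to scaling, to $Q_n$;
\item $\cR\ge0$ and the universal cover of $M$ is holomorphically isometric to a product $\C^k\times(\CP^{n_1},\omega_1)\times\dots\times(\CP^{n_\ell},\omega_\ell)$, where $k\ge1$ or $\ell\ge2$.
\end{enumerate}
\end{thm}

This sharpens \cite[Theorem~B]{BNPSW25}, where the first alternative is that $M$ has the rational cohomology of $\CP^n$. Known classification theorems reduce Theorem~\ref{rigid} to the study of manifolds satisfying
\begin{equation}\tag{$*$}\label{star}
\begin{gathered}
\text{$\cR$ is $\tfrac n2$-semipositive, the open set $M_-:=\{\lambda_1<0\}$ is nonempty,}\\
\text{and the restricted holonomy group is $\mathrm U(n)$.}
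\end{gathered}
\end{equation}
We show that \eqref{star} implies $M\cong\CP^n$ in three steps, namely Theorems~\ref{bott}, \ref{index} and~\ref{RR} below.

\subsection{A Bochner-Kodaira identity for line bundle valued forms}
In a unitary frame, let $I_i$ and $I_{\bar i}$ be the contractions with $\p/\p z^i$ and $\p/\p\bar z^i$. For $v\in\Sym^2T$ set
\begin{equation}
T_v=\sum\overline{v^{ij}}\,dz^i\wedge I_{\bar j},\qquad T_v^*=\sum v^{ij}\,d\bar z^j\wedge I_i.
\end{equation}
Let $\{v_A\}$ be a unitary basis of $\Sym^2T$ with $\cR v_A=\lambda_Av_A$. For a $(p,q)$-form $\phi$ with values in a Hermitian holomorphic line bundle, define
\begin{equation}
B(\phi)=\sum_A\lambda_A|T_{v_A}\phi|^2,\qquad B^*(\phi)=\sum_A\lambda_A|T^*_{v_A}\phi|^2.
\end{equation}
Here $B(\phi)$ is the quadratic curvature term $\frac14\la(\cR\otimes\mathrm{Id})\mathbb T_\phi,\mathbb T_\phi\ra$ of \cite{WY25}. We write $\nabla=\nabla'+\nabla''$ for the type decomposition of the connection, and put $D_i\phi=\nabla_i\phi-\frac1{p+1}I_i\p\phi$.

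\begin{thm}\label{BK}
Let $E$ be a Hermitian holomorphic line bundle on a compact K\"ahler manifold $(M,\omega)$ with $\sq R^E=c\,\omega$ for a constant $c>0$, and let $p,q\ge1$. Every $\bp$-harmonic $\phi\in\Omega^{p,q}(M,E)$ is primitive and satisfies
\begin{equation}\label{key}
p(n-q+1)\int_M\big(|\nabla''\phi|^2+B(\phi)\big)+q(p+1)\int_M\big(|D\phi|^2+B^*(\phi)\big)=0.
\end{equation}
Consequently, $H^{p,q}_{\bp}(M,E)=0$ if $\cR$ is $m$-positive with
\[
m\le\frac n2+\frac{(n-p-q)(q-1)}{2(p+1)}.
\]
\end{thm}

The constant $c$ does not appear in \eqref{key}. For $(p,q)=(n-1,1)$, the vanishing theorem \cite[Theorem~1.7]{WY25} for Nakano positive bundles requires $m=1$, while Theorem~\ref{BK} allows $m=\frac n2$ for these line bundles.

Recall that $M$ satisfies \emph{Bott vanishing} if $H^q(M,\Omega^p_M\otimes E)=0$ for all $p\ge0$, $q\ge1$ and all ample line bundles $E$. Analyzing the equality case, we obtain:

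\begin{thm}\label{bott}
If $(M,\omega)$ satisfies \eqref{star}, then $M$ is a Fano manifold with the rational cohomology of $\CP^n$, and it satisfies Bott vanishing.
\end{thm}

\subsection{Rational curves and the Fano index}
The \emph{index} of a Fano manifold is the largest integer dividing $K_M^{-1}$ in $\operatorname{Pic}(M)$.

\begin{thm}\label{index}
If $(M,\omega)$ satisfies \eqref{star}, then the index of $M$ is at least $\frac n2+1$.
\end{thm}

The curvature condition gives this lower bound for the anticanonical degree of every rational curve. To pass to the index, we show that all these degrees are multiples of the smallest one. We then use that the second homology of a rationally connected manifold is generated by rational curves. This last fact was recently established by Hu and Wu \cite{HW26}; see also \cite{Wu26}. As these are preprints, we include a short proof, and claim no novelty for it.

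The final step involves no curvature.

\begin{thm}\label{RR}
Let $M$ be a Fano manifold of dimension $n\ge2$ with the rational cohomology of $\CP^n$ and index at least $\frac n2+1$. If $M$ satisfies Bott vanishing, then $M\cong\CP^n$.
\end{thm}

Its proof rests on the characterizations of $\CP^n$ and $Q_n$ in \cite{ADK08,DP13}. For Bott vanishing on Fano manifolds of Picard number one, see also \cite{KT25,Wan26}.

\section{The symmetrized curvature operator}

Pointwise computations are made in normal coordinates. Thus $e_i=\p/\p z^i$ is a unitary basis of $T_xM$, and the monomials $dz^I\wedge d\bar z^J$ are orthonormal. We denote by $L$ and $\Lambda$ the Lefschetz operators.

The first lemma is the eigenvalue argument of \cite{PW21,NPW23}, written as an identity so that the equality case can be read off.

\begin{lemma}\label{weight}
Suppose that $\sigma_m\ge0$ at a point, and put $\mu=\lambda_{\lceil m\rceil}$. Let $P$ be a Hermitian form on $\Sym^2T$ and $\kappa>0$ a number with $0\le P(v)\le\kappa|v|^2$ and $\tr P\ge m\kappa$. Then
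\begin{equation}\label{weightid}
\begin{split}
\sum_A\lambda_AP(v_A)={}&\kappa\sigma_m+\mu(\tr P-m\kappa)\\
&+\sum_{\lambda_A<\mu}(\mu-\lambda_A)\big(\kappa-P(v_A)\big)+\sum_{\lambda_A>\mu}(\lambda_A-\mu)P(v_A),
\end{split}
\end{equation}
and all terms on the right are nonnegative. If $\lambda_1<0$, then $\mu>0$.
\end{lemma}

\begin{proof}
By definition,
\begin{equation}\label{sigma}
\sigma_m=m\mu-\sum_{\lambda_A<\mu}(\mu-\lambda_A).
\end{equation}
Substituting this in the right side of \eqref{weightid} gives the left side. Since $\sigma_m\ge0$, formula \eqref{sigma} shows that $\mu\ge0$, and that $\mu=0$ is possible only if $\lambda_1=0$.
\end{proof}

For orthogonal subspaces $V,W\subset T_xM$ with unitary bases $\{e_i\}$ and $\{e_\alpha\}$, we write $R(V,W)=\sum_{i,\alpha}R_{i\bar i\alpha\bar\alpha}$.

\begin{cor}\label{mixed}
Suppose that $\cR$ is $\frac n2$-semipositive.
\begin{enumerate}
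\item If $\dim V\cdot\dim W\ge\frac n2$, then $R(V,W)\ge0$. If moreover $\dim V\cdot\dim W>\frac n2$ and $x\in M_-$, then $R(V,W)>0$.
\item The Ricci curvature is nonnegative, and it is positive on $M_-$.
\end{enumerate}
\end{cor}

\begin{proof}
We apply Lemma~\ref{weight} with $m=\frac n2$ and $\kappa=1$. For (1), take
\[
P(v)=\tfrac12\sum_{i,\alpha}|\la v,e_i\otimes e_\alpha+e_\alpha\otimes e_i\ra|^2.
\]
Then $\tr P=\dim V\cdot\dim W$ and $\sum\lambda_AP(v_A)=2R(V,W)$. For (2), take
\[
P(v)=\tfrac14\sum_{j=1}^n|\la v,e_1\otimes e_j+e_j\otimes e_1\ra|^2.
\]
Then $\tr P=\frac{n+1}2$ and $\sum\lambda_AP(v_A)=\mathrm{Ric}(e_1,\bar e_1)$.
\end{proof}

The following estimates are taken from \cite[Theorem~1.3 and Lemma~4.3]{WY25}. We recall their proof.

\begin{lemma}\label{Tv}
Let $\phi$ be a $(p,q)$-form with $p+q\ge1$. Then
\begin{equation}\label{Tbound}
|T_v\phi|^2\le\frac{(p+1)q}{p+q}|v|^2|\phi|^2,\qquad
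|T_v^*\phi|^2\le\frac{p(q+1)}{p+q}|v|^2|\phi|^2.
\end{equation}
If $\phi$ is primitive, then
\begin{equation}\label{Ttrace}
\sum_A|T_{v_A}\phi|^2=\frac{q(n-p+1)}2|\phi|^2,\qquad
\sum_A|T^*_{v_A}\phi|^2=\frac{p(n-q+1)}2|\phi|^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $T_v^*\phi=\overline{T_v\bar\phi}$, it is enough to treat $T_v$. By Takagi's factorization we may assume that $v=\sum t_i\,e_i\otimes e_i$ with $t_i\ge0$. Then $T_v=\sum t_i\,dz^i\wedge I_{\bar i}$ does not change the sets $I\cap J$ and $I\cup J$ of a monomial $dz^I\wedge d\bar z^J$. So we may assume that these two sets are the same for all monomials of $\phi$.

Put $K=(I\cup J)\setminus(I\cap J)$, $a=p-|I\cap J|$ and $b=q-|I\cap J|$. If $b=0$, then $T_v\phi=0$, so let $b\ge1$. The monomials are indexed by the sets $S=I\setminus J\subset K$ with $|S|=a$. Let $f(S)$ be the absolute value of the corresponding coefficient of $\phi$, and set
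\[
X=\sum_Sf(S)^2\sum_{i\in K\setminus S}t_i^2,\qquad Y=\sum_Sf(S)^2\sum_{j\in S}t_j^2.
\]
Then $X+Y\le|v|^2|\phi|^2$ and $|T_v\phi|^2\le X+\Sigma$, where
\[
\Sigma=\sum_S\ \sum_{i\in K\setminus S,\ j\in S}t_it_j\,f(S)\,f\big((S\cup\{i\})\setminus\{j\}\big).
\]
Apply $2xy\le x^2+y^2$ to each term, pairing $f(S)$ first with $t_i$ and then with $t_j$. This gives $\Sigma\le aX$ and $\Sigma\le bY$. Averaging with weights $\frac{b-1}{a+b}$ and $\frac{a+1}{a+b}$, we get
\[
|T_v\phi|^2\le\frac{(a+1)b}{a+b}(X+Y).
\]
The factor equals $1+\frac{a(b-1)}{a+b}$, which is nondecreasing in $a$ and in $b$. This proves \eqref{Tbound}. Finally,
\[
2\sum_A|T_{v_A}\phi|^2=\sum_{i,j}\la dz^i\wedge I_{\bar j}\phi,\ dz^i\wedge I_{\bar j}\phi+dz^j\wedge I_{\bar i}\phi\ra=q(n-p+1)|\phi|^2-|\Lambda\phi|^2,
\]
which gives \eqref{Ttrace}.
\end{proof}

\section{Proofs of Theorem \ref{BK} and Theorem \ref{bott}}

In this section $E$ is a Hermitian holomorphic line bundle with $\sq R^E=c\,\omega$ for a constant $c$. On $E$-valued forms one has
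\begin{equation}\label{comm}
[\nabla_i,\nabla_{\bar j}]=\sum_{k,\ell}R_{i\bar jk\bar\ell}\big(d\bar z^\ell\wedge I_{\bar k}-dz^k\wedge I_\ell\big)+c\,\delta_{ij}.
\end{equation}
The formulas $\bp=\sum d\bar z^j\wedge\nabla_{\bar j}$ and $\bp^*=-\sum I_{\bar i}\nabla_i$, together with the K\"ahler symmetries, give on $(p,q)$-forms
\[
\Delta_{\bp}-(\nabla'')^*\nabla''=\sum d\bar z^j\wedge I_{\bar i}[\nabla_i,\nabla_{\bar j}]
=\sum R_{i\bar jk\bar\ell}\,(d\bar z^j\wedge I_\ell)(dz^k\wedge I_{\bar i})+cq.
\]
The last sum is $\sum\lambda_AT_{v_A}^*T_{v_A}$. We obtain the formula of \cite[Theorem~1.1]{WY25} and its complex conjugate:
\begin{align}
(\Delta_{\bp}\phi,\phi)&=\|\nabla''\phi\|^2+\int_MB(\phi)+cq\|\phi\|^2,\label{BK1}\\
(\Delta_{\p}\phi,\phi)&=\|\nabla'\phi\|^2+\int_MB^*(\phi)-cp\|\phi\|^2.\label{BK2}
\end{align}

\begin{proof}[Proof of Theorem \ref{BK}]
The K\"ahler identities give $[\Lambda,\Delta_{\bp}]=c\Lambda$. If $\phi$ is harmonic, then $\Delta_{\bp}\Lambda\phi=-c\Lambda\phi$, and hence $\Lambda\phi=0$.

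The rest of the argument applies to any primitive harmonic form, with $c\ge0$. We have $\p^*\phi=\sq[\Lambda,\bp]\phi=0$. By the Akizuki-Nakano identity $\Delta_{\bp}=\Delta_\p+c(p+q-n)$,
\begin{equation}\label{dphi}
\|\p\phi\|^2=(\Delta_\p\phi,\phi)=c(n-p-q)\|\phi\|^2.
\end{equation}
Since $\p\phi=\sum dz^i\wedge\nabla_i\phi$ and $\sum|I_i\p\phi|^2=(p+1)|\p\phi|^2$, we have, as in \cite{GM75},
\[
|D\phi|^2=|\nabla'\phi|^2-\frac1{p+1}|\p\phi|^2.
\]
Therefore \eqref{BK1}, \eqref{BK2} and \eqref{dphi} give
\[
\int_M\big(|\nabla''\phi|^2+B(\phi)\big)=-cq\|\phi\|^2,\qquad
\int_M\big(|D\phi|^2+B^*(\phi)\big)=c\,\frac{p(n-q+1)}{p+1}\|\phi\|^2.
\]
Eliminating $c$ proves \eqref{key}.

The curvature term in \eqref{key} is $\sum\lambda_AP(v_A)$, where
\begin{equation}\label{Pdef}
P(v)=p(n-q+1)|T_v\phi|^2+q(p+1)|T^*_v\phi|^2.
\end{equation}
By Lemma~\ref{Tv}, $P(v)\le\kappa|v|^2$, where
\[
\kappa=\frac{pq(p+1)(n+2)}{p+q}|\phi|^2,\qquad\text{and}\qquad\tr P=\frac{pq(n-q+1)(n+2)}2|\phi|^2.
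\]
At a point where $\phi\ne0$, we have $p+q\le n$ by primitivity, and
\begin{equation}\label{ratio}
\frac{\tr P}\kappa=\frac{(p+q)(n-q+1)}{2(p+1)}=\frac n2+\frac{(n-p-q)(q-1)}{2(p+1)}.
\end{equation}
If $\cR$ is $m$-positive and $m$ is at most this number, then the curvature term is positive there by Lemma~\ref{weight}. Hence \eqref{key} forces $\phi=0$.
\end{proof}

\begin{prop}\label{vanish}
Assume \eqref{star} and $c\ge0$. Then every primitive $\bp$-harmonic form $\phi\in\Omega^{p,q}(M,E)$ with $q\ge1$ is zero.
\end{prop}

\begin{proof}
Suppose that $\phi\ne0$. We use Lemma~\ref{weight} with $m=\frac n2$. Note that if $\nabla''\phi=0$, then the metric identifies $\phi$ with a holomorphic section of $\Omega^p_M\otimes\Lambda^qT\otimes E$. In that case $\phi$ is nonzero at some point of $M_-$.

\smallskip
\emph{Step 1. The cases $p=0$ and $p=q=1$, $c>0$.}
By Lemma~\ref{Tv}, we may take $\kappa=\frac{(p+1)q}{p+q}|\phi|^2$ for the form $v\mapsto|T_v\phi|^2$. Its trace is then
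\[
\frac{(p+q)(n-p+1)}{2(p+1)}\,\kappa.
\]
This is greater than $\frac n2\kappa$ if $p=0$, and equal to $\frac n2\kappa$ if $p=q=1$. In both cases $B(\phi)\ge0$, so \eqref{BK1} gives $c=0$, $\nabla''\phi=0$ and $B(\phi)=0$. This excludes the second case. If $p=0$, then $B(\phi)>0$ at the points of $M_-$ where $\phi\neq0$, again a contradiction.

\smallskip
\emph{Step 2. Reduction to $q=1$ and $2\le p\le n-2$.}
Let $p\ge1$, and let $P$ be as in \eqref{Pdef}. By \eqref{key}, \eqref{ratio} and Lemma~\ref{weight},
\[
\nabla''\phi=0,\qquad D\phi=0,\qquad\sum\lambda_AP(v_A)=0.
\]
If $c=0$ or $p+q=n$, then $\p\phi=0$ by \eqref{dphi}, and so $\phi$ is parallel. It then defines a holonomy invariant line in the space of primitive $(p,q)$-forms. This is impossible, because that space is an irreducible $\mathrm U(n)$-module of dimension greater than one.

Hence $c>0$ and $p+q<n$. Fix $x\in M_-$ with $\phi(x)\ne0$, trivialize $E_x$, and normalize so that $|\phi(x)|=1$. At $x$ we have $\mu>0$, and every term on the right of \eqref{weightid} vanishes. By \eqref{ratio}, $q=1$, and by Step~1, $p\ge2$. Put $s=p+1$, so that $3\le s\le n-1$.

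\smallskip
\emph{Step 3. The curvature at $x$.}
Let $v=v_A$ with $\lambda_A<\mu$. Since $P(v)=\kappa$, equality holds in both parts of \eqref{Tbound}:
\[
|T_v\phi|=1,\qquad|T_v^*\phi|^2=2-\frac2s.
\]
Choose the frame so that $v=\sum_{i=1}^kt_i\,e_i\otimes e_i$ with $t_i>0$ and $\sum t_i^2=1$. Consider the $(s,0)$-form $\Theta=T_v\phi$. As $T_v$ has norm at most $1$ on $(p,1)$-forms, we have $\phi=T_v^*\Theta$ and $T_vT_v^*\Theta=\Theta$. On the other hand, $T_vT_v^*dz^I=\big(\sum_{i\in I,\,i\le k}t_i^2\big)dz^I$. So every monomial of $\Theta$ contains $dz^1\wedge\dots\wedge dz^k$. In particular $k\le s$, and
\[
2-\frac2s=|T_v^*T_v^*\Theta|^2=4\sum_{i<j}t_i^2t_j^2=2-2\sum t_i^4\le2-\frac2k.
\]
It follows that $k=s$, that all $t_i$ equal $s^{-1/2}$, and that
\begin{equation}\label{normal}
\phi=s^{-1/2}\sum_{a=1}^sd\bar z^a\wedge I_a\Theta,\qquad\Theta\in\C^*\cdot dz^1\wedge\dots\wedge dz^s.
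\end{equation}

The space $W=\operatorname{span}(e_1,\dots,e_s)$ is determined by $\phi$, since $W^\perp=\{X\in T_xM:I_X\phi=0\}$. The map $w\mapsto T_w^*\Theta$ is injective on $\Sym^2W$. Hence $\phi$ determines $v$ up to a scalar, and $\lambda_1$ is the only $\lambda_A$ below $\mu$. From $\sigma_{n/2}=0$ and \eqref{sigma} we get $\mu-\lambda_1=\frac n2\mu$.

Next let $w=v_A$ with $\lambda_A>\mu$. Then $P(w)=0$, so $T_w^*\phi=0$, that is,
\[
\sum_{i,a\le s}\ \sum_jw^{ij}\,d\bar z^j\wedge d\bar z^a\wedge I_iI_a\Theta=0.
\]
For distinct $i,j,a\le s$, the coefficient of $d\bar z^j\wedge d\bar z^a\wedge I_iI_a\Theta$ is $w^{ij}$, and that of $d\bar z^i\wedge d\bar z^a\wedge I_iI_a\Theta$ is $w^{ii}+w^{aa}$. Since $s\ge3$, we conclude that $w\perp\Sym^2W$. Thus
\[
\la\cR u,u'\ra=\mu\la u,u'\ra-\frac n2\mu\la u,v\ra\la v,u'\ra\qquad\text{for }u,u'\in\Sym^2W.
\]
In particular,
\begin{equation}\label{twocomp}
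R_{1\bar22\bar1}=\frac\mu2,\qquad R_{1\bar21\bar2}=-\frac{n\mu}{2s}.
\end{equation}

\smallskip
\emph{Step 4. The contradiction.}
The equation $D\phi=0$ implies that $I_X\nabla_X\phi=0$ for all $(1,0)$-vectors $X$ on $M$. Differentiating this tensor identity and using $\nabla''\phi=0$, we find $I_1[\nabla_1,\nabla_{\bar2}]\phi=0$. So no monomial of $[\nabla_1,\nabla_{\bar2}]\phi$ contains $dz^1$. However, by \eqref{comm}, \eqref{normal} and \eqref{twocomp}, the coefficient of $d\bar z^1\wedge I_2\Theta$ in this form is
\[
s^{-1/2}\big(R_{1\bar22\bar1}+R_{1\bar21\bar2}\big)=s^{-1/2}\,\frac\mu2\Big(1-\frac ns\Big)\ne0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{bott}]
Apply Proposition~\ref{vanish} to the trivial line bundle. After conjugation, it shows that all primitive harmonic forms of positive degree vanish. By the Lefschetz decomposition, $M$ has the rational cohomology of $\CP^n$. In particular $c_1(M)$ is a multiple of $[\omega]$, and this multiple is positive by Corollary~\ref{mixed}. So $M$ is Fano.

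If $E$ is ample, then $c_1(E)$ is a positive multiple of $[\omega]$. By the $\p\bp$-lemma, $E$ has a metric with $\sq R^E=c\,\omega$ and $c>0$. Harmonic $E$-valued forms are primitive, as shown in the proof of Theorem~\ref{BK}, so Proposition~\ref{vanish} gives Bott vanishing.
\end{proof}

\section{Rational curves of indecomposable degree}

In this section we assume \eqref{star}, so that Theorem~\ref{bott} applies. The \emph{degree} of a curve means its anticanonical degree. Let $\Gamma\subset\Z_{>0}$ be the set of degrees of nonconstant morphisms $\PP^1\to M$. We call $d\in\Gamma$ \emph{indecomposable} if it is not a sum of two or more elements of $\Gamma$. Every element of $\Gamma$ is a sum of indecomposable ones.

We use the following standard facts; see \cite[Chapter~II]{Kol96} and \cite{FP97}.
\begin{itemize}
\item Each component of the scheme $\Mor_d(\PP^1,M)$ of morphisms of degree $d$ has dimension at least $d+n$. Equality holds if it contains a \emph{free} morphism, that is, one with $f^*T$ globally generated. All rational curves of a given degree through a general point are free.
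\item If $d$ is indecomposable, a genus zero stable map of degree $d$ has exactly one nonconstant component, which is birational onto its image. Hence $\Mor_d(\PP^1,M)/\mathrm{Aut}(\PP^1,0)$ is projective and carries a universal $\PP^1$-bundle with a section.
\item If $d$ is indecomposable, only finitely many rational curves of degree $d$ pass through two given distinct points (bend and break).
\end{itemize}
We also use an elementary remark. If a vector bundle $\cS$ on $\PP^1$ is generically generated by a space $\mathcal N$ of sections, then $H^1(\cS)=0$, and so
\begin{equation}\label{degree}
\deg\cS\ge\dim\mathcal N-\rk\cS.
\end{equation}
If all sections in $\mathcal N$ vanish at $0$, applying this to $\cS(-1)$ gives $\deg\cS\ge\dim\mathcal N$.

\begin{lemma}\label{quot}
Let $U$ be a smooth projective variety of dimension $a\ge1$, and let $e:U\to M$ be generically finite onto its image. Let $\cS\subset e^*T$ be a saturated subsheaf of corank $b$ which contains the image of $de$. If $ab\ge\frac n2$, then
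\[
c_1(e^*T/\cS)\cdot e^*[\omega]^{a-1}\ge0.
\]
The inequality is strict if $ab>\frac n2$ and $e(U)$ meets $M_-$.
\end{lemma}

\begin{proof}
The sheaf $\cS$ is a subbundle outside a set of codimension two. After blowing up over this set, we may assume that it is a subbundle everywhere. By the projection formula, this does not change the intersection number.

Give $e^*T/\cS$ the quotient metric. At a point where $e$ is an immersion, let $V$ be the image of $de$ and let $W=\cS^\perp$. Curvature increases in quotient bundles. So the first Chern form of $e^*T/\cS$, multiplied by $e^*\omega^{a-1}$, is at least a positive constant times $R(V,W)\,e^*\omega^a$. Now apply Corollary~\ref{mixed} and integrate.
\end{proof}

\begin{prop}\label{length}
Let $d$ be indecomposable. Then $d\ge\frac n2+1$, and the rational curves of degree $d$ through a general point of $M$ sweep out a closed subset of dimension $d-1$.
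\end{prop}

\begin{proof}
Let $\cH$ be an irreducible component of $\Mor_d(\PP^1,M)$, with the reduced structure. It is invariant under $\mathrm{Aut}(\PP^1)$. Let $Y\subset M$ be the subvariety swept out by its members, and let $b$ be the codimension of $Y$. Choose a general point $x\in Y$; in particular $Y$ is smooth at $x$. If $b=0$, we choose $x$ in $M_-$. Let $\cH_x$ be an irreducible component of $\{f\in\cH:f(0)=x\}$, and put
\[
a=\dim\cH_x-1\ge d+b-1.
\]
Resolving the singularities of $\cH_x/\mathrm{Aut}(\PP^1,0)$, we obtain a $\PP^1$-bundle $\pi:U\to K$ over a smooth projective variety, with $\dim U=a$. It has a section $\sigma$ and a morphism $e:U\to Y$ with $e(\sigma)=\{x\}$. By bend and break, $e$ is generically finite onto its image.

Let $f\in\cH_x$ be general. The tangent space $T_f\cH_x$ is an $(a+1)$-dimensional space of sections of $f^*T$ vanishing at $0$. It generically generates a subbundle $\cS_f$ of rank $\dim e(U)=a$, which contains the image of $df$. Hence $\deg\cS_f\ge a+1$, and
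\begin{equation}\label{negquot}
\deg(f^*T/\cS_f)\le-b.
\end{equation}

Suppose that $b>0$. By \eqref{negquot} and Lemma~\ref{quot} applied to $f$, we have $n-a<\frac n2$, that is, $a>\frac n2$. Let $\cS\subset e^*T$ be the saturated subsheaf which agrees with $e^*TY$ over the smooth locus of $Y$. It is a subbundle along $\sigma$ and along the general fiber $f$ of $\pi$. Since $x$ and $f$ are general, the evaluation map $\cH\to Y$ at $0$ is a submersion at $f$. So $\cS|_f$ is generically generated by $T_f\cH$, and \eqref{degree} gives
\[
\deg\cS|_f\ge(d+n)-(n-b)=d+b.
\]
Thus $c_1(e^*T/\cS)$ is negative on the fibers of $\pi$. It is zero on $\sigma$, where $e^*T/\cS$ is the constant bundle $T_xM/T_xY$. Now
\[
H^2(U,\mathbb R)=\mathbb R\,e^*[\omega]\oplus\pi^*H^2(K,\mathbb R),
\]
and $e^*[\omega]$ also vanishes on $\sigma$. Therefore $c_1(e^*T/\cS)$ is a negative multiple of $e^*[\omega]$. Since $e^*[\omega]^a>0$ and $ab>\frac n2$, this contradicts Lemma~\ref{quot}.

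Hence $b=0$. Then $f$ is free and $\dim e(U)=a=d-1$. The curve $f$ passes through $x\in M_-$, so \eqref{negquot} and the strict case of Lemma~\ref{quot} give $n-a\le\frac n2$. This means that $d\ge\frac n2+1$.
\end{proof}

The next proof starts, as in Wi\'sniewski's work \cite{Wis90}, by intersecting the loci of two families of curves.

\begin{prop}\label{onedegree}
There is only one indecomposable degree.
\end{prop}

\begin{proof}
Suppose that $d_1<d_2$ are indecomposable. By Proposition~\ref{length}, $d:=d_1+d_2\ge n+3$. Let $\cM$ be the moduli space of genus zero stable maps to $M$ of degree $d$ with two marked points $p_1,p_2$, and let $\mathrm{ev}:\cM\to M\times M$ be the evaluation map.

Let $\Delta_1\subset\cM$ be the closed set of maps with a node which cuts the domain into a part $C'\ni p_1$ of degree $d_1$ and a part $C''\ni p_2$ of degree $d_2$. Define $\Delta_2$ in the same way, with the two degrees exchanged. Then
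\begin{equation}\label{disjoint}
\Delta_1\cap\Delta_2=\emptyset.
\end{equation}
Indeed, a map in both sets would split a part of degree $d_2$ into parts of degrees $d_1$ and $d_2-d_1$. We shall contradict the Hodge index theorem on a fiber of $\mathrm{ev}$.

\smallskip
\emph{Step 1. Construction of the fiber.}
Let $(x,y)\in M\times M$ be general. The curves of degree $d_1$ through $x$ and those of degree $d_2$ through $y$ sweep out closed sets whose dimensions add up to $d-2>n$. These sets meet, because $M$ has the rational cohomology of $\CP^n$. Hence $\mathrm{ev}(\Delta_1)=M\times M$.

A point of $\Delta_1\cup\Delta_2$ over $(x,y)$ has two nonconstant components, one through $x$ and one through $y$. Both are free and birational onto their images. Such a stable map is unobstructed and has no automorphisms. Near it, $\cM$ is smooth of dimension $d+n-1$, and the maps with irreducible domain are dense. Moreover $\Delta_i$ is a smooth divisor there, whose normal bundle is the tensor product of the tangent lines of $C'$ and $C''$ at the node.

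Choose an irreducible component $Z$ of $\cM$ with $\mathrm{ev}(Z\cap\Delta_1)=M\times M$. Its general point has domain $\PP^1$, on which $p_1$ and $p_2$ move freely. So $Z$ is invariant under the exchange of $p_1$ and $p_2$, and therefore $\mathrm{ev}(Z\cap\Delta_2)=M\times M$ as well.

Let $\widetilde Z$ be the normalization of $Z$, and let $\widetilde Z\to S\to M\times M$ be the Stein factorization of $\mathrm{ev}$. Since $S$ is irreducible and finite over $M\times M$, the preimages of $\Delta_1$ and $\Delta_2$ both map onto $S$. Let $F$ be a general fiber of $\widetilde Z\to S$, lying over $(x,y)$. It is an irreducible normal projective variety of dimension
\[
\ell=d-n-1\ge2,
\]
and $\Delta_1$, $\Delta_2$ cut out nonzero effective Cartier divisors $D_1$, $D_2$ on $F$.

\smallskip
\emph{Step 2. The normal bundle of $D_i$.}
Let $z:D_i\to M$ be the image of the node. We claim the numerical equivalence
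\begin{equation}\label{normalbundle}
\mathcal O(D_i)|_{D_i}\equiv\Big(\frac1{d_1}+\frac1{d_2}\Big)z^*c_1(M).
\end{equation}
Take a smooth complete curve mapping to $D_i$, and consider over it the family of the parts $C'$, of degree $j\in\{d_1,d_2\}$. Forget the node and stabilize. We get a ruled surface with a morphism $e$ to $M$, a section $\sigma$ contracted to $x$, and a section $\tau$ with $e|_\tau=z$. The tangent line of $C'$ at the node has degree $(\tau-\sigma)\cdot\tau$.

The class $e^*c_1(M)$ has degree $j$ on a fiber $\Phi$ and degree $0$ on $\sigma$. Hence it is numerically equivalent to $j(\sigma-(\sigma^2)\Phi)$. Since $(\tau-\sigma)^2=0$, we find
\[
e^*c_1(M)\cdot\tau=j(\sigma\cdot\tau-\sigma^2)=j\,(\tau-\sigma)\cdot\tau.
\]
The same computation applies to $C''$, and \eqref{normalbundle} follows.

\smallskip
\emph{Step 3. The contradiction.}
The marked points move freely on $C'$ and $C''$. So the locus in $\Delta_i$ where the node has the same image as $p_1$ or $p_2$ is nowhere dense. As $(x,y)$ is general, $z\notin\{x,y\}$ on a dense open subset of $D_i$. On that subset $z$ has finite fibers, by bend and break. Thus $z$ is nonconstant on every component of $D_i$.

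Let $A$ be an ample divisor on $F$. By \eqref{normalbundle} and \eqref{disjoint},
\[
D_1^2\cdot A^{\ell-2}>0,\qquad D_2^2\cdot A^{\ell-2}>0,\qquad D_1\cdot D_2\cdot A^{\ell-2}=0.
\]
This contradicts the Hodge index theorem on a general complete intersection surface in $F$.
\end{proof}

\section{Proof of Theorem \ref{index}}

We need the following result of \cite{HW26}. The proof given here grafts many small rational curves onto a smooth sphere. This idea comes from Donaldson's approximation of instantons \cite{Don93} and from Gournay's Runge theorem \cite{Gou12}.

\begin{thm}\label{IHC}
Let $M$ be a rationally connected projective manifold. The homology class of any smooth map $u:\PP^1\to M$ is an integral linear combination of classes of rational curves.
\end{thm}

\begin{proof}
\emph{Step 1. Families of rational curves.}
Every $x\in M$ has a coordinate ball $\mathbb B$ with holomorphic maps $\Phi_1,\dots,\Phi_n:\mathbb B\times\PP^1\to M$ such that
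\[
\Phi_i(x',0)=x',\qquad V_i:=\p_w\Phi_i(\cdot,0)\ \text{ is a frame of $T$ over $\mathbb B$}.
\]
Here $w$ is the affine coordinate on $\PP^1$. Indeed, by \cite[IV.3.9]{Kol96} there is $f:\PP^1\to M$ with $f(0)=x$ and $f^*T$ ample. Since $H^1(f^*T(-2))=0$, the map which sends a morphism to its $1$-jet at $0$ is a submersion at $f$. Take a local holomorphic section of this map, and evaluate it on $n$ independent constant vector fields close to $f'(0)$.

For small $w$, we set $\widetilde V_i(x',w)=(\p_{x'}\Phi_i)^{-1}\p_w\Phi_i$. Then $\widetilde V_i(\cdot,0)=V_i$.

\smallskip
\emph{Step 2. Maps close to $u$.}
Choose local biholomorphisms $\Exp_x:(T_xM,0)\to(M,x)$ depending smoothly on $x$. For instance, embed $M$ in a projective space, and invert the orthogonal projection of $M$ to $T_xM$ in the affine chart centered at $x$.

Let $\cE=u^*T$. After composing $u$ with a reflection, we may assume that $\deg\cE\ge0$. We identify the smooth bundle $\cE$ with $\mathcal O(\deg\cE)\oplus\mathcal O^{n-1}$. Then $H^1(\cE)=0$, so $\bp_\cE:W^{1,4}\to L^4$ has a bounded right inverse $G$. By the Sobolev embedding theorem, $G$ is compact as an operator from $L^4$ to the H\"older space $C^{1/4}$.

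For a small section $\xi$ of $\cE$, put $g_\xi(z)=\Exp_{u(z)}\xi(z)$. As $\Exp_x$ is holomorphic,
\begin{equation}\label{dbar}
\bp g_\xi=J(z,\xi)\big(\bp_\cE\xi+b(z,\xi)\big).
\end{equation}
Here $J(z,\xi)$ is the differential of $\Exp_{u(z)}$ at $\xi(z)$, and $b$ is a smooth function of $(z,\xi(z))$.

Choose finitely many disjoint open sets $\Omega\subset\PP^1$ whose union has full measure, with two properties. Each $\Omega$ is relatively compact in a coordinate disc, over which we trivialize $\cE$. Each $u(\overline\Omega)$ lies in a ball $\mathbb B$ as in Step~1. Let
\[
\mathcal B=\{\xi:\|\xi\|_{C^{1/4}}\le\varepsilon\},
\]
with $\varepsilon$ so small that $g_\xi(\overline\Omega)$ stays in a fixed compact subset of $\mathbb B$ for $\xi\in\mathcal B$. The set $\mathcal B$ is convex and compact in $C^0$. Over $\overline\Omega$ we write
\[
J(z,\xi)\,b(z,\xi)=\sum_i\beta_i(z,\xi)\,V_i(g_\xi)\,d\bar z.
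\]

\smallskip
\emph{Step 3. The grafting data.}
For $\rho>0$, consider the closed squares $Q\subset\Omega$ of the grid of mesh $\rho$, and let $z_Q$ be their centers. In the interior of each $Q$ place $n$ disjoint closed discs $D_{Q,i}$ of radius $s=\rho/(4n)$. Let $\zeta$ be the translate of the coordinate $z$ which is centered in $D_{Q,i}$. The annulus $A_{Q,i}=\{s/2\le|\zeta|\le s\}$ has area $\theta\rho^2$, where $\theta$ depends only on $n$.

Given $\xi\in\mathcal B$, put $a=a_{Q,i}=\theta^{-1}\beta_i(z_Q,\xi(z_Q))$, and define $w:D_{Q,i}\to\PP^1$ by
\[
w=a\Big(\frac{s^2}\zeta-\bar\zeta\Big)\ \text{ on }A_{Q,i},\qquad w=\frac{3as^2}{4\zeta}\ \text{ on }\{|\zeta|\le s/2\}.
\]
(If $a=0$, then $w\equiv0$.) This map is Lipschitz, vanishes on $\p D_{Q,i}$, and is holomorphic on the inner disc. On $A_{Q,i}$ it satisfies $|w|=O(\rho)$ and $\p w/\p\bar z=-a$. For small $\rho$, we may therefore define an $\cE$-valued $(0,1)$-form by
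\[
\nu_\rho(\xi)=a_{Q,i}\,J(z,\xi)^{-1}\widetilde V_i(g_\xi,w)\,d\bar z\ \text{ on each }A_{Q,i},\qquad\nu_\rho(\xi)=0\ \text{ elsewhere}.
\]

\smallskip
\emph{Step 4. A fixed point.}
Let $r_\rho(\xi)=\nu_\rho(\xi)-b(\cdot,\xi)$. These forms are bounded in $L^\infty$, uniformly in $\rho$ and $\xi$. For fixed $\rho$, they depend continuously on $\xi\in\mathcal B\subset C^0$. By the choice of $a_{Q,i}$ and the equicontinuity of $\mathcal B$, the mean value of $r_\rho(\xi)$ over $Q$ tends to $0$ as $\rho\to0$, uniformly in $Q$ and $\xi$. The measure of the complement of the squares also tends to $0$.

Hence, for any sequences $\rho_k\to0$ and $\xi_k\in\mathcal B$, the forms $r_{\rho_k}(\xi_k)$ converge weakly to $0$ in $L^4$. Since $G$ is compact,
\[
\sup_{\xi\in\mathcal B}\|Gr_\rho(\xi)\|_{C^{1/4}}\to0\qquad\text{as }\rho\to0.
\]
So for small $\rho$, the continuous map $\xi\mapsto Gr_\rho(\xi)$ sends $\mathcal B$ to itself. By Schauder's theorem it has a fixed point $\xi$, which lies in $W^{1,4}$. By \eqref{dbar}, the map $g=g_\xi$ satisfies
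\[
\frac{\p g}{\p\bar z}=a_{Q,i}\widetilde V_i(g,w)\ \text{ on each }A_{Q,i},\qquad\bp g=0\ \text{ elsewhere}.
\]

\smallskip
\emph{Step 5. The holomorphic sphere.}
Define $\tilde g=\Phi_i(g,w)$ on each $D_{Q,i}$, and $\tilde g=g$ elsewhere. This is a continuous map of class $W^{1,4}$. On $A_{Q,i}$ we have
\[
\frac{\p\tilde g}{\p\bar z}=\p_{x'}\Phi_i\cdot a_{Q,i}\widetilde V_i(g,w)-a_{Q,i}\,\p_w\Phi_i=0.
\]
Away from the annuli, $\bp\tilde g=0$ is clear. So $\tilde g:\PP^1\to M$ is holomorphic.

On $D_{Q,i}$, the maps $(g,w)$ and $(g,0)$ into $\mathbb B\times\PP^1$ have the same boundary values. Their difference is a cycle, homologous to a multiple of $\{x'\}\times\PP^1$. Therefore $[\tilde g]-[g]$ is an integral combination of classes of the rational curves $\Phi_i(x',\cdot)$. Since $[g]=[u]$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
A Fano manifold is rationally connected \cite{Cam92,KMM92} and simply connected \cite{Kob61}. Hence $H_2(M,\Z)=\pi_2(M)$, and $\operatorname{Pic}(M)=H^2(M,\Z)=\operatorname{Hom}(H_2(M,\Z),\Z)$.

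By Propositions~\ref{length} and~\ref{onedegree}, there is an integer $d\ge\frac n2+1$ which divides the degree of every rational curve. By Theorem~\ref{IHC}, $d$ divides all values of $c_1(M)$ on $H_2(M,\Z)$. So $K_M^{-1}$ is divisible by $d$ in $\operatorname{Pic}(M)$.
\end{proof}

\section{Proofs of Theorem \ref{RR}, Theorem \ref{rigid} and Theorem \ref{main}}

We use the following special case of a theorem of Druel and Paris \cite[Theorems~A and~B]{DP13}, which extends that of Araujo, Druel and Kov\'acs \cite{ADK08}.

\begin{thm}\label{DP}
Let $H$ be an ample line bundle on a projective manifold $M$ of dimension $n$. If $H^0(M,T^{\otimes j}\otimes H^{-l})\ne0$ for some $l\ge j\ge1$, then $M\cong\CP^n$ or $M\cong Q_n$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{RR}]
Let $r$ be the index. Write $K_M^{-1}=H^r$, and $\mathcal F(k)=\mathcal F\otimes H^k$ for a sheaf $\mathcal F$. Suppose that $M\not\cong\CP^n$. Then $r\le n$ by Kobayashi-Ochiai \cite{KO73}.

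The manifold $M$ is not a hyperquadric. Indeed, $b_2(Q_2)=2$. For $n\ge3$, on $Q_n$ one has $\Omega^{n-1}(n-2)\cong T(-2)\cong\Omega^1$, and $H^1(Q_n,\Omega^1)\neq0$ violates Bott vanishing. Therefore Theorem~\ref{DP} gives
\begin{equation}\label{nosections}
H^0\big(M,\Lambda^jT(-l)\big)=0\qquad\text{for }l\ge j\ge0,\ (j,l)\ne(0,0).
\end{equation}

For $m\in\Z$, consider
\[
S(m)=\sum_{j=0}^n(-1)^j\chi\big(M,\Omega^j(j-m)\big).
\]
If $x_1,\dots,x_n$ are the Chern roots of $T(-1)$, then $\sum(-1)^j\Omega^j(j)$ has Chern character $\prod(1-e^{-x_i})=c_n(T(-1))$. By the Hirzebruch-Riemann-Roch theorem,
\[
S(m)=\int_Mc_n(T(-1)),
\]
which does not depend on $m$.

Now let $m\in\{n-r,\,n-r+1\}$. Since $n+2\le2r\le2n$, we have $0\le m\le r-1$. We evaluate the terms of $S(m)$.
\begin{enumerate}
\item If $j=m$, then $\chi(\Omega^m)=(-1)^m$, because $M$ has the Hodge numbers of $\CP^n$. This term contributes $1$.
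\item If $j<m$, then Serre duality and Bott vanishing give
\[
\chi\big(\Omega^j(j-m)\big)=(-1)^nh^0\big(\Omega^{n-j}(m-j)\big)=(-1)^nh^0\big(\Lambda^jT(m-j-r)\big).
\]
This is zero by \eqref{nosections}, as $r-m+j\ge j+1$.
\item If $j>m$, then Bott vanishing gives
\[
\chi\big(\Omega^j(j-m)\big)=h^0\big(\Lambda^{n-j}T(j-m-r)\big).
\]
Here $m+r-j\ge n-j$. By \eqref{nosections}, this number is zero unless $j=n$ and $m=n-r$, in which case it is $1$.
\end{enumerate}
Thus $S(n-r+1)=1$ and $S(n-r)=1+(-1)^n$. These numbers are different, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We first recall the computation of Calabi and Vesentini \cite{CV60}. On an irreducible compact Hermitian symmetric space of rank at least two, $\cR$ has exactly two eigenvalues $\lambda_-<0<\lambda_+$. If $\nu$ is the multiplicity of $\lambda_-$, then $\cR$ is $m$-semipositive exactly when $m\ge m_0:=\nu(1-\lambda_-/\lambda_+)$. The values are as follows.
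\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l|c|c|c|c}
space & $n$ & $\lambda_-/\lambda_+$ & $\nu$ & $2m_0/n$\\ \hline
$\mathrm{Gr}(a,a+b)$, $a,b\ge2$ & $ab$ & $-1$ & $\binom a2\binom b2$ & $(a-1)(b-1)$\\
$\mathrm{SO}(2a)/\mathrm U(a)$, $a\ge4$ & $\binom a2$ & $-2$ & $\binom a4$ & $\binom{a-2}2$\\
$\mathrm{Sp}(a)/\mathrm U(a)$, $a\ge2$ & $\binom{a+1}2$ & $-\frac12$ & $\frac{a^2(a^2-1)}{12}$ & $\binom a2$\\
$Q_n$, $n\ge3$ & $n$ & $1-\frac n2$ & $1$ & $1$\\
type $E_6$ & $16$ & $-3$ & $10$ & $5$\\
type $E_7$ & $27$ & $-4$ & $27$ & $10$
\end{tabular}
\end{center}
The last entry equals $1$ only for $Q_n$ and for $\mathrm{Gr}(2,4)=Q_4$, $\mathrm{SO}(8)/\mathrm U(4)=Q_6$ and $\mathrm{Sp}(2)/\mathrm U(2)=Q_3$.

Suppose that $\cR\ge0$ everywhere. Then the holomorphic bisectional curvature is nonnegative. By Mok's theorem \cite{Mok88}, the universal cover of $M$ is holomorphically isometric to a product of a flat $\C^k$, projective spaces with K\"ahler metrics, and irreducible compact Hermitian symmetric spaces of rank at least two. Factors of the last kind do not occur, since they have $\lambda_-<0$. If the universal cover is $\CP^n$, then $M=\CP^n$, because every automorphism of $\CP^n$ has a fixed point. Otherwise we are in case (3).

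Suppose now that $M_-\ne\emptyset$. Then $n\ge3$, as $\frac n2$-semipositivity means $\cR\ge0$ when $n=2$. If the restricted holonomy were reducible, the de Rham decomposition would give at each point a nontrivial splitting $T_xM=V\oplus W$ with $R(V,W)=0$. Since $\dim V\cdot\dim W\ge n-1>\frac n2$, this contradicts Corollary~\ref{mixed}. By the same corollary, $M$ is not Ricci-flat. Berger's classification \cite{Ber55} leaves two possibilities.

If $M$ is locally symmetric, then its Ricci curvature is positive, and so it is simply connected \cite{Kob61}. It is thus an irreducible compact Hermitian symmetric space, of rank at least two because $\lambda_1<0$. By the table, we are in case (2).

Otherwise the restricted holonomy group is $\mathrm U(n)$, and \eqref{star} holds. By Theorems~\ref{bott}, \ref{index} and~\ref{RR}, $M$ is biholomorphic to $\CP^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
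In case (2) of Theorem~\ref{rigid}, $\sigma_{n/2}\equiv0$. In case (3), $\cR$ is semipositive and its kernel has dimension at least $n-1\ge\lceil\frac n2\rceil$, so again $\sigma_{n/2}\equiv0$. Hence, if $\cR$ is $\frac n2$-semipositive and $\sigma_{n/2}>0$ at a single point, then $M$ is biholomorphic to $\CP^n$.
\end{proof}

\begin{thebibliography}{ELNPSW26}

\bibitem[ADK08]{ADK08} Carolina Araujo, St\'ephane Druel and S\'andor Kov\'acs. Cohomological characterizations of projective spaces and hyperquadrics. \emph{Invent. Math.}, 174:233--253, 2008.

\bibitem[Ber55]{Ber55} Marcel Berger. Sur les groupes d'holonomie homog\`ene des vari\'et\'es \`a connexion affine et des vari\'et\'es riemanniennes. \emph{Bull. Soc. Math. France}, 83:279--330, 1955.

\bibitem[BNPSW25]{BNPSW25} Kyle Broder, Jan Nienhaus, Peter Petersen, James Stanfield and Matthias Wink. Vanishing theorems for Hodge numbers and the Calabi curvature operator. arXiv:2503.06870.

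\bibitem[CV60]{CV60} Eugenio Calabi and Edoardo Vesentini. On compact, locally symmetric K\"ahler manifolds. \emph{Ann. of Math.}, 71:472--507, 1960.

\bibitem[Cam92]{Cam92} Fr\'ed\'eric Campana. Connexit\'e rationnelle des vari\'et\'es de Fano. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 25:539--545, 1992.

\bibitem[DFL26]{DFL26} Zhi-Lin Dai, Hai-Ping Fu and Yao Lu. K\"ahler Einstein manifolds and the Calabi curvature operator. arXiv:2609.05106.

\bibitem[Don93]{Don93} Simon Donaldson. The approximation of instantons. \emph{Geom. Funct. Anal.}, 3:179--200, 1993.

\bibitem[DP13]{DP13} St\'ephane Druel and Matthieu Paris. Characterizations of projective spaces and hyperquadrics. \emph{Asian J. Math.}, 17, 2013. arXiv:1012.5238.

\bibitem[ELNPSW26]{ELNPSW26} Hasan M. El-Hasan, Xiaolong Li, Jan Nienhaus, Peter Petersen, James Stanfield and Matthias Wink. A characterization of complex projective space via the Calabi curvature operator. arXiv:2608.23778.

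\bibitem[FP97]{FP97} William Fulton and Rahul Pandharipande. Notes on stable maps and quantum cohomology. \emph{Proc. Sympos. Pure Math.}, 62, Part 2:45--96, 1997.

\bibitem[GM75]{GM75} Sylvestre Gallot and Daniel Meyer. Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne. \emph{J. Math. Pures Appl.}, 54:259--284, 1975.

\bibitem[Gou12]{Gou12} Antoine Gournay. A Runge approximation theorem for pseudo-holomorphic maps. \emph{Geom. Funct. Anal.}, 22:311--351, 2012.

\bibitem[HW26]{HW26} Wenchuan Hu and Peihan Wu. One-cycles on rationally connected varieties. arXiv:2612.01264.

\bibitem[KT25]{KT25} Tatsuro Kawakami and Burt Totaro. Endomorphisms of varieties and Bott vanishing. \emph{J. Algebraic Geom.}, 34, 2025.

\bibitem[Kob61]{Kob61} Shoshichi Kobayashi. On compact K\"ahler manifolds with positive definite Ricci tensor. \emph{Ann. of Math.}, 74:570--574, 1961.

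\bibitem[KO73]{KO73} Shoshichi Kobayashi and Takushiro Ochiai. Characterizations of complex projective spaces and hyperquadrics. \emph{J. Math. Kyoto Univ.}, 13:31--47, 1973.

\bibitem[Kol96]{Kol96} J\'anos Koll\'ar. \emph{Rational curves on algebraic varieties}. Springer, Berlin, 1996.

\bibitem[KMM92]{KMM92} J\'anos Koll\'ar, Yoichi Miyaoka and Shigefumi Mori. Rational connectedness and boundedness of Fano manifolds. \emph{J. Differential Geom.}, 36:765--779, 1992.

\bibitem[Mok88]{Mok88} Ngaiming Mok. The uniformization theorem for compact K\"ahler manifolds of nonnegative holomorphic bisectional curvature. \emph{J. Differential Geom.}, 27:179--214, 1988.

\bibitem[Mor79]{Mor79} Shigefumi Mori. Projective manifolds with ample tangent bundles. \emph{Ann. of Math.}, 110:593--606, 1979.

\bibitem[NPW23]{NPW23} Jan Nienhaus, Peter Petersen and Matthias Wink. Betti numbers and the curvature operator of the second kind. \emph{J. Lond. Math. Soc.}, 108:1642--1668, 2023.

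\bibitem[OT80]{OT80} Koichi Ogiue and Shun-ichi Tachibana. Kaehler manifolds of positive curvature operator. \emph{Proc. Amer. Math. Soc.}, 78:548--550, 1980.

\bibitem[PW21]{PW21} Peter Petersen and Matthias Wink. New curvature conditions for the Bochner technique. \emph{Invent. Math.}, 224:33--54, 2021.

\bibitem[SY80]{SY80} Yum-Tong Siu and Shing-Tung Yau. Compact K\"ahler manifolds of positive bisectional curvature. \emph{Invent. Math.}, 59:189--204, 1980.

\bibitem[Wan26]{Wan26} Jiahe Wang. Families of smooth Fano fourfolds of Picard rank 1 without Bott vanishing. arXiv:2606.13466.

\bibitem[WY25]{WY25} Mingwei Wang and Xiaokui Yang. Weitzenb\"ock-Bochner-Kodaira formulas with quadratic curvature terms. arXiv preprint, September 2025.

\bibitem[Wi\'s90]{Wis90} Jaros{\l}aw Wi\'sniewski. On a conjecture of Mukai. \emph{Manuscripta Math.}, 68:135--141, 1990.

\bibitem[Wu26]{Wu26} Peihan Wu. Approximation of sections over real curves. arXiv:2611.41331.

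\end{thebibliography}

\end{document}
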